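\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{main}{Main Theorem}
\newcommand{\R}{{\mathbf R}}
\newcommand{\cone}{{\mathcal C}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}

\begin{document}

\begin{center}
\Large\sc
Existence versus uniqueness of symplectic forms\\ on a projective surface
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}

The symplectic forms on a rational or ruled surface are classified by their
cohomology classes, and Seiberg--Witten theory tells which classes occur.
We show that this classification does not extend to all K\"ahler surfaces.
On the blow-up at one point of a ball quotient with $p_g=1$, either some class
satisfying the inequalities of Taubes contains no symplectic form, or two
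cohomologous symplectic forms are not related by any diffeomorphism.
The reason is an explicit arc of classes which does not lift to a path of forms.

\section*{Introduction}

There are two basic questions about the symplectic forms on a closed four-manifold:
which cohomology classes contain one, and whether it is unique up to
diffeomorphism, \cite{li}, \cite{sal}. For rational and ruled surfaces both have
the simplest possible answer, \cite{lm}, \cite{ll}.

The symplectic classes are known whenever $b^+=1$, \cite{ll}. For a minimal
K\"ahler surface of general type with $p_g>0$, T.-J.~Li \cite{li} asked whether all
classes $\alpha$ with $\alpha^2>0$ and $\alpha\cdot K\neq0$ occur. On a blow-up, the
inequalities of Taubes only add that the exceptional classes have non-zero area.
The analogous conditions are known to suffice for the blown-up four-torus \cite{lms}
and for elliptic surfaces of positive Euler number \cite{dl}.

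Uniqueness up to \emph{isotopy} has recently been disproved for irrational ruled
surfaces, see \cite[1.2]{ln}, and for the four-torus \cite{t4}. To our knowledge
uniqueness up to \emph{diffeomorphism} is open in dimension four. On ball quotients
it holds among K\"ahler forms, \cite{ln}.

Our aim is to show that the two questions cannot both have a positive answer for all
K\"ahler surfaces. We do not decide which of them fails. Moreover our surface is not
minimal, so Li's question for minimal surfaces remains open. What follows for the
minimal model is recorded in the last corollary.

The argument has three steps. In the first section we follow Taubes' canonical curve
along a path of symplectic forms, and use inflation to spread the path to a square of
forms on a further blow-up. In the second we show, by wall crossing in families, that
a square which encloses a class $A$ of square zero forces pseudoholomorphic curves in
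classes close to the multiples of $A$. The use of families of Seiberg--Witten
equations to produce curves is due to Kronheimer \cite{kr} and Li--Liu \cite{llf}. In
the third we choose the path so that the genus of these curves is too small for the
Gromov norm of $A$.

\begin{main}
Let $X$ be a smooth compact quotient of the complex two-ball with $p_g=1$, for
instance the Cartwright--Steger surface {\rm\cite{cs}}, and let $K$ be its canonical
class. Let $Z$ be the blow-up of $X$ at one point, $E$ the exceptional class and
$$
\cone=\{\alpha\in H^2(Z;\R)\mid \alpha^2>0,\ \alpha\cdot K>0,\ \alpha\cdot E>0\}.
$$
Then some class in $\cone$ contains no symplectic form, or some class in $\cone$
contains two symplectic forms which are not related by any diffeomorphism of $Z$.
\end{main}

\section*{Families of symplectic forms by inflation}

Throughout, $X$ is as in the theorem and $N=K^2=9\chi({\mathcal O}_X)$. Its signature
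is $\chi({\mathcal O}_X)=2-q$, so $b^+=3$ and $b^-=1+q\geq1$. Let $M$ be the blow-up
of $Z$ at $N$ further points. Its exceptional classes are $E_0=E,E_1,\dots,E_N$, and
$K_M=K+\sum_{j=0}^N E_j$. We identify $H_2$ with $H^2$.

For a class $D$ on $Z$ or $M$, let $\|D\|$ be the Gromov norm of its image in
$H_2(X;\R)$. Since $X$ is negatively curved, this is a norm on $H_2(X;\R)$, \cite{gr}.
A class represented by a map from a closed surface of genus $g$ satisfies
\begin{equation}\label{norm}
\|D\|\leq\max(0,4g-4).
\end{equation}
In particular, the real class of a sphere or a torus lies in the span of the
exceptional classes.

By a \emph{curve} we mean a somewhere injective pseudoholomorphic curve with closed
connected domain. A \emph{cycle} is a finite sum of distinct curves with positive
integer multiplicities. If the canonical class is $\kappa$, a curve $C$ of genus $g$
satisfies
\begin{equation}\label{adj}
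C^2+\kappa\cdot C=2g-2+2\delta,\qquad {\rm ind}\,C=C^2-\kappa\cdot C-2\delta,
\end{equation}
where the integer $\delta\geq0$ vanishes if and only if $C$ is embedded. The index is
even. In a generic $d$-parameter family of compatible almost complex structures it is
at least $-d$, \cite{ms}.

We use two theorems of Taubes for symplectic manifolds with $b^+>1$. First, the
canonical class is a Seiberg--Witten basic class, and every other basic class has
strictly smaller pairing with the symplectic form, \cite{t1}. Second, the
Seiberg--Witten invariant of the canonical spin$^c$ structure twisted by $D$ equals,
up to sign, the Gromov invariant ${\rm Gr}(D)$, \cite{t3}.

The basic classes of $Z$ are $\pm K\pm E$, each with invariant $\pm1$, \cite{fm}.
Hence every symplectic class of positive square has non-zero pairing with $K$ and $E$.
It therefore lies in $\cone$, up to sign and up to the reflection in $E$. A symplectic
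form with class in $\cone$ has the canonical spin$^c$ structure of the complex
surface. Its Gromov invariant is $\pm1$ on $0,E,K,K+E$ and vanishes on all other
classes.

\begin{lemma}\label{follow}
Let $\om_t$, $-1\leq t\leq1$, be a smooth path of symplectic forms on $Z$ with classes
in $\cone$. Then there are a smooth map $t:[0,1]\to[-1,1]$ with $t(0)=-1$, $t(1)=1$,
and smooth isotopies of disjoint connected embedded surfaces $C_\tau,S_\tau$ in the
classes $K,E$ which are symplectic for $\om_{t(\tau)}$.
\end{lemma}

\begin{proof}
Choose a generic path $J_t$ of compatible almost complex structures with generic end
points, and put $I(D)=D^2-(K+E)\cdot D$. Every $J_t$-curve has $I(C)\geq2\delta\geq0$.
By (\ref{adj}) a curve of genus at least two has positive square. A curve of genus at
most one has class $mE$ with $m\geq1$. As $I(mE)=m-m^2$, it is an embedded sphere of
class $E$. By positivity of intersections there is at most one such sphere for each $t$.

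A cycle of class $E$ must contain this sphere, since $E^2<0$, and then has no area left
for other components. So ${\rm Gr}(E)\neq0$, Gromov compactness and automatic
transversality show that the sphere $S^t$ exists for all $t$ and depends smoothly on
$t$.

Next consider the space ${\mathcal M}$ of pairs $(t,C)$, where $C$ is an embedded
$J_t$-curve of class $K$. It is a one-manifold with boundary over $t=\pm1$. A limit of
such curves is a connected cycle $mS^t+\sum m_iC_i$ with $m\geq0$ and all $C_i$ of
genus at least two. We have
$$
-m^2-m=I(K-mE)=\sum_i m_iI(C_i)+\sum_i m_i(m_i-1)C_i^2+2\sum_{i<j}m_im_j\,C_i\cdot C_j .
$$
All terms on the right are non-negative, so they vanish and $m=0$. Being connected,
the limit is a single embedded curve of multiplicity one. Thus ${\mathcal M}$ is
compact.

At $t=-1$, for a class $D$ with $I(D)=0$, let $\nu(D)$ be the number modulo two of
embedded curves of class $D$. There are no tori, so ${\rm Gr}(D)$ counts disjoint
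unions of such curves, and the components of a union lie in different classes. Since
${\rm Gr}(K)$ is odd, there is a class $D\neq E$ with $\nu(D)\neq0$. Choose one of least
area. Then disconnected unions contribute an even number to ${\rm Gr}(D)$, so
${\rm Gr}(D)$ is odd. As $D\cdot E\geq0$, we get $D=K$.

Hence ${\mathcal M}$ has an odd number of points over $t=-1$, and one of its components
is an arc from $t=-1$ to $t=1$. Parametrize it as $(t(\tau),C_\tau)$ and put
$S_\tau=S^{t(\tau)}$. The two surfaces are disjoint because $K\cdot E=0$.
\end{proof}

We recall the inflation lemma, \cite{lm}, \cite{lu}. Let $\Sigma$ be a connected
symplectic surface with area $a$ and square $-m\leq0$. Then the symplectic form $\om$
can be deformed, within any given neighbourhood of $\Sigma$, through symplectic forms
of class $[\om]+\beta\Sigma$. This is possible for all $\beta\geq0$ with $m\beta<a$. We
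apply it to the classes
$$
\hat C=K-E_1-\dots-E_N,\qquad \hat S=E-E_1-E_2
$$
on $M$, which have squares $0$ and $-3$.

\begin{prop}\label{square}
In the situation of lemma \ref{follow}, suppose that $[\om_t]\cdot K$ and
$[\om_t]\cdot E$ are constant and that $[\om_t]\cdot E>\frac34$. Then for all
sufficiently small $\e>0$ there is a family $\Om_{\tau,\rho}$ of symplectic forms on
$M$, parametrized by $[0,1]\times[-\frac14,1]$, with canonical class $K_M$ and
$$
[\Om_{\tau,\rho}]=[\om_{t(\tau)}]-\e\sum_{i=1}^NE_i+
\begin{cases}\rho\,\hat C&\text{for }\rho\geq0,\\
|\rho|\,\hat S&\text{for }\rho\leq0.\end{cases}
$$
\end{prop}

\begin{proof}
Pulling back the forms $\om_{t(\tau)}$ by an isotopy, we may assume that $C_\tau=C$ and
$S_\tau=S$ do not move. Their areas are constant. By Moser's argument and the
symplectic neighbourhood theorem with parameters, we may thus assume that the forms do
not depend on $\tau$ near $C\cup S$.

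Join $C$ to $S$ by an embedded arc $\gamma$ which meets them only at its ends. Near
$C\cup\gamma\cup S$, the $\tau$-derivative of the form has a primitive which is zero
near $C\cup S$. After subtracting an exact form, this primitive vanishes at all points
of $\gamma$ as well. The corresponding Moser flow fixes $C\cup\gamma\cup S$. So after
one more isotopy, all the forms agree on a connected open set $U\supset C\cup S$.

Choose distinct points $p_1,\dots,p_N\in C$, with Darboux charts in which $C$ is a
complex line. The compactly supported symplectomorphisms of $U$ act transitively on
ordered $N$-tuples of germs of Darboux charts at distinct points. So one of them
carries $S$ to a surface $S'$ which coincides with $C$ near $p_1$ and $p_2$ and misses
the other $p_i$.

Blow up the points $p_i$ with weight $\e$. The proper transforms of $C$ and $S'$ are
symplectic surfaces of classes $\hat C$ and $\hat S$, and the second has area greater
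than $\frac34$. Inflate along the first for $\rho\geq0$ and along the second for
$\rho\leq0$. The two inflations are never performed together, so it does not matter how
the surfaces meet. All modifications take place in a compact part of $U$ and are
independent of $\tau$.
\end{proof}

After a reparametrization of $\rho$ near zero we may regard this family as smooth.

\section*{Curves in classes close to the light cone}

In this section we only use that $b^+(M)=3$. For a metric $g$, a real self-dual form
$\mu$ and a spin$^c$ structure with Chern class $c$, we write the Seiberg--Witten
equations as
\begin{equation}\label{sw}
{\mathcal D}\phi=0,\qquad F^+=\mu-\sigma(\phi).
\end{equation}
Here $F$ is the real curvature form of class $2\pi c$, and $\sigma(\phi)$ is the usual
quadratic expression, whose norm is a constant multiple of $|\phi|^2$.

\begin{lemma}\label{vanish}
Let $(g,\eta,\mu_0)$ range over a compact family, where $\eta$ and $\mu_0$ are
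$g$-self-dual and $\eta$ is closed. Then there is a constant $L$, independent of the
spin$^c$ structure, with the following property. If (\ref{sw}) has a solution with
$\mu=r\eta+\mu_0$ for some $r\geq1$, then $c\cdot[\eta]\geq-L$.
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula gives
$$
\int|\nabla\phi|^2+\tfrac14\,{\rm scal}_g|\phi|^2
=c_0\int\langle F^+,\sigma(\phi)\rangle
$$
with a universal constant $c_0>0$. Hence
$\int\langle F^+,\sigma(\phi)\rangle\geq-L_1\int|\sigma(\phi)|$. Pairing the second
equation of (\ref{sw}) with $F^+$, we get
\begin{align*}
2\pi r\,c\cdot[\eta]
&=\int|F^+|^2-\int\langle F^+,\mu_0\rangle+\int\langle F^+,\sigma(\phi)\rangle\\
&\geq\int|F^+|^2-\int|F^+||\mu_0|-L_1\int\big(r|\eta|+|\mu_0|+|F^+|\big)
\ \geq\ -L_2\,r .
\end{align*}
The constants $L_1,L_2$ depend only on the family.
\end{proof}

The set ${\mathcal P}$ of real classes of positive square is homotopy equivalent to
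$S^2$. We need two known results.

\medskip\noindent
{\it Wall crossing}, \cite{llf}, see also \cite[\S5]{bk}. Let $(g_b,\mu_b)$,
$b\in S^2$, be a family of metrics and perturbations. Let $h_b$ be the $g_b$-self-dual
harmonic part of $\mu_b-2\pi c$. Suppose that $h_b$ never vanishes, that
$h:S^2\to{\mathcal P}$ has non-zero degree, and that the Dirac operator has complex
index $d\geq1$. Then (\ref{sw}) has a solution for some $b$.

Indeed, evaluate on the parametrized moduli space the $(d-1)$-st power of the point
class times the top class of the Jacobian torus. The result is zero for a constant
family, and by the wall crossing formula it is $\pm\deg h$ in general.

\medskip\noindent
{\it Taubes' compactness theorem}, \cite[Thm.\,1.3]{t2}, in the form for families used
in \cite{kr}. Let $(\Om_b,J_b)$ be a compact smooth family of symplectic forms with
compatible almost complex structures. Let $g_b$ be the associated metrics, and let
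$\mu_{0,b}$ be the self-dual curvature of Taubes' canonical connection. Consider
(\ref{sw}) for the canonical spin$^c$ structure twisted by $D\neq0$, with
$\mu=r\Om_b+\mu_{0,b}$. If there are solutions for a sequence $(b_i,r_i)$ with
$r_i\to\infty$, then $D$ is the class of a $J_b$-holomorphic cycle for some $b$.

\begin{prop}\label{curves}
Let $A,n'$ be real classes of square zero with $A\cdot n'>0$. Let $e_1,e_2$ span a
positive definite plane orthogonal to both. Let $(\Om_b,J_b)$ be a smooth family of
symplectic forms with canonical class $K_M$ and compatible almost complex structures,
parametrized by a square $B$, such that
\begin{enumerate}
\item $[\Om_b]\cdot n'>0$ for all $b\in B$,
\item $[\Om_b]\cdot A<0$ for all $b\in\partial B$,
\item the loop $([\Om_b]\cdot e_1,[\Om_b]\cdot e_2)$, $b\in\partial B$, has non-zero
winding number about the origin.
\end{enumerate}
Let $A_k$ be integral classes, for $k$ in an unbounded set of positive integers, such
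that $A_k-kA$ is bounded and $A_k^2-K_M\cdot A_k\to\infty$. Then for all large $k$ there
is a $b\in B$ such that $A_k$ is the class of a $J_b$-holomorphic cycle.
\end{prop}

\begin{proof}
Attach a disc $B'$ to $B$ along the boundary to get a sphere. Put $\eta_b=\Om_b$ on
$B$, and extend the metrics $g_b$ and the self-dual forms $\mu_{0,b}$ over $B'$ in any
way.

Since $A$ is non-zero and of square zero, its self-dual harmonic part is non-zero for
every metric. The $g_b$-self-dual harmonic forms with negative pairing against $A$
therefore form a bundle of open half-spaces. By the second condition, $\eta_b$ extends
over $B'$ as a section of this bundle. The forms $\eta_b$ over $B'$ need not be
symplectic.

We claim that $b\mapsto[\eta_b]$ has non-zero degree as a map $S^2\to{\mathcal P}$.
Write classes as $u=pA+p'n'+w$ with $w$ orthogonal to $A$ and $n'$, and put
$$
\Pi(u)=(p+p',\ u\cdot e_1,\ u\cdot e_2).
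$$
The kernel of $\Pi$ is a maximal negative definite subspace, so
$\Pi:{\mathcal P}\to\R^3\setminus\{0\}$ is a homotopy equivalence. If $u\in{\mathcal P}$
is mapped to the first coordinate axis, then $w^2\leq0$ and hence $pp'>0$. Now $p>0$ on
$B$ and $p'<0$ on $B'$. Thus the image of $B$ misses the negative half of that axis,
and the image of $B'$ misses the positive half. The degree is therefore, up to sign,
the winding number in the third condition.

The spin$^c$ structure twisted by $A_k$ has Chern class $c_k=2A_k-K_M$. Its Dirac index
is $\frac12(A_k^2-K_M\cdot A_k)$ plus a constant. Moreover
$c_k\cdot[\eta_b]=2kA\cdot[\eta_b]+O(1)$ tends to $-\infty$ uniformly on $B'$. Fix $k$ so
large that the index is positive and that lemma \ref{vanish} excludes solutions over
$B'$ with $\mu=r\eta_b+\mu_{0,b}$, for all $r\geq1$.

For large $r$ the map $h$ of this family is homotopic to $b\mapsto[\eta_b]$. So wall
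crossing provides a solution, which must lie over $B$. Now let $r\to\infty$ and apply
Taubes' theorem.
\end{proof}

\section*{Symplectic classes and their representatives}

The cycles just obtained may be reducible and non-reduced. Their genus can nevertheless
be bounded if their class is symmetric in the exceptional classes.

\begin{lemma}\label{genus}
Let $J$ be compatible with a symplectic form on $M$ which has canonical class $K_M$ and
is positive on all $E_j$. Suppose that all $J$-curves have index at least $-2$. If $D$ is
the class of a $J$-holomorphic cycle and $D\cdot E_0=\dots=D\cdot E_N=a\geq1$, then
$$
\|D\|\leq2\,(D^2+K_M\cdot D).
$$
\end{lemma}

\begin{proof}
Adding the two equations (\ref{adj}) gives $C^2\geq g-2+2\delta$ for every curve. So
curves of genus at least two have non-negative square.

A curve of genus at most one is a non-zero integral combination of the $E_j$, so it has
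negative square and $\delta=0$. A torus would have $C^2=-1$ and $K_M\cdot C=1$, hence
class $-E_j$ and negative area. A sphere has $(C^2,K_M\cdot C)=(-1,-1)$ or $(-2,0)$,
hence class $E_j$ or $E_i-E_j$.

Write $D=P+Q$, where $P=\sum m_iC_i$ collects the components of genus $g_i\geq2$ and $Q$
collects the spheres. Let $\ell\geq0$ be the total multiplicity of the spheres of square
$-1$. Then $D\cdot Q=a\ell$, $K_M\cdot Q=-\ell$ and $Q^2\leq0$. Hence
$$
P^2+K_M\cdot P=D^2+K_M\cdot D-(2a-1)\ell+Q^2\leq D^2+K_M\cdot D .
$$
All products $C_i\cdot C_j$ are non-negative, and $\|Q\|=0$. So (\ref{norm}) and
(\ref{adj}) yield
$$
\|D\|\leq\sum m_i(4g_i-4)\leq2\sum m_i(C_i^2+K_M\cdot C_i)\leq2\,(P^2+K_M\cdot P).
$$
The two inequalities give the claim.
\end{proof}

We can now write down the arc. The orthogonal complement of $K$ in $H^2(X;\R)$ has
signature $(2,1+q)$. So it contains classes $n,n',e$ with
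$$
n^2=n'^2=0,\qquad n\cdot n'=1,\qquad e^2=1,\qquad e\cdot n=e\cdot n'=0 .
$$
Since $\|n\|>0$, we may fix $R\geq1$ with
\begin{equation}\label{large}
R\,\|n\|>12N+6+\|K\|+\|n'\| .
\end{equation}
For $-1\leq t\leq1$ put
$$
x_t=Rn+te+\frac{1-t^2}{2R}\,n'-E\ \in H^2(Z;\R).
$$
Then $x_t^2=0$, $x_t\cdot K=0$ and $x_t\cdot E=1$.

Call $\xi\in H^2(Z;\R)$ \emph{admissible} if $x_t+\xi\in\cone$ for all $t$. The
admissible classes form an open set. It contains $s(n'+K)$ for every $s>0$, so it has
the origin in its closure.

\begin{prop}\label{nolift}
If $\xi$ is admissible and sufficiently small, there is no continuous path $\om_t$,
$-1\leq t\leq1$, of symplectic forms on $Z$ with $[\om_t]=x_t+\xi$.
\end{prop}

\begin{proof}
Put $\theta=1/(8N)$ and
$$
A=Rn+(1-\theta)K+\frac{1+N(2\theta-\theta^2)}{2R}\,n'-\sum_{j=0}^NE_j\ \in H^2(M;\R).
$$
Direct computation gives $A^2=0$, $A\cdot n'=R$ and
$$
2\,x_t\cdot A=N(2\theta-\theta^2)-t^2,\qquad \hat C\cdot A=-N\theta,\qquad
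\hat S\cdot A=-1 .
$$
Moreover $0<K_M\cdot A\leq2N+1$. The classes $e_1=e$ and
$e_2=K-\frac{(1-\theta)N}{R}\,n'$ span a positive definite plane orthogonal to $A$ and
$n'$.

Consider the model classes $u=x_t+\rho\hat C$ for $0\leq\rho\leq1$ and
$u=x_t+|\rho|\hat S$ for $-\frac14\leq\rho\leq0$. They satisfy $u\cdot n'=R$. Since
$N(2\theta-\theta^2)<\frac14$, on the four sides we have
$$
\begin{array}{lll}
\rho=1: & 2\,u\cdot A\leq-N\theta^2,\quad & u\cdot e_2=N\theta>0,\\[1mm]
\rho=-\frac14:\quad & 2\,u\cdot A<-\frac14, & u\cdot e_2=-N(1-\theta)<0,\\[1mm]
t=\pm1: & 2\,u\cdot A<-\frac34, & u\cdot e_1=\pm1 .
\end{array}
$$
These signs persist when a sufficiently small class is added to $u$. This, together with
$|\xi\cdot E|<\frac14$, is the smallness we require of $\xi$.

Suppose a path $\om_t$ exists. Non-degeneracy is an open condition, so we may take the
path to be smooth without changing the classes. Prop.\,\ref{square} gives a square of
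symplectic forms on $M$ with classes $u+\xi-\e\sum_{i\geq1}E_i$, where $t=t(\tau)$. For
small $\e$ the table shows that it satisfies the three conditions of
prop.\,\ref{curves}, with winding number $\pm1$. It does not matter that $t(\tau)$ may
fail to be monotone. All $E_j$ have positive area throughout the square. Choose a
generic family of compatible almost complex structures, so that lemma \ref{genus}
applies to each member.

By Dirichlet's approximation theorem, there are arbitrarily large integers $k$ and
integral classes $A'_k$ with $A'_k-kA\to0$. Put $A_k=A'_k+K_M$. For large $k$ we have
$A_k\cdot E_j=k-1$ for all $j$, and
$$
A_k^2=2k\,K_M\cdot A+o(k),\qquad K_M\cdot A_k=k\,K_M\cdot A+O(1).
$$
In particular $A_k^2-K_M\cdot A_k\to\infty$. So by prop.\,\ref{curves}, $A_k$ is the
class of a holomorphic cycle for some member of the family. Lemma \ref{genus} gives
$\|A_k\|\leq6k\,K_M\cdot A+o(k)$, and therefore
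$$
\|A\|\leq6\,K_M\cdot A\leq12N+6 .
$$
On the other hand $\|A\|\geq R\|n\|-\|K\|-\|n'\|$ by the definition of $A$. This
contradicts (\ref{large}).
\end{proof}

The main theorem follows from this, in a more precise form.

\begin{thm}\label{final}
There is a real analytic arc $\alpha_t$, $-1\leq t\leq1$, in $\cone$ for which at least
one of the following holds.
\begin{enumerate}
\item Some $\alpha_t$ contains no symplectic form.
\item For all but countably many $t$ in some non-empty open interval, $\alpha_t$
contains two symplectic forms which are not related by any diffeomorphism of $Z$.
\end{enumerate}
\end{thm}

\begin{proof}
The automorphism group of the integral cohomology lattice is countable. So we may choose
$\xi$ as in prop.\,\ref{nolift} such that no non-trivial automorphism fixes $x_0+\xi$.
Put $\alpha_t=x_t+\xi$. This is polynomial in $t$, so each non-trivial automorphism fixes
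$\alpha_t$ for only finitely many $t$. Call $t$ \emph{general} if only the identity fixes
$\alpha_t$. All but countably many $t$ are general.

Suppose both statements are false. Each $\alpha_t$ then contains a symplectic form, and
by openness this form extends to a smooth family representing the nearby classes of the
arc. By compactness we can cover $[-1,1]$ by a chain of relatively open intervals
$I_1,\dots,I_m$, in which only neighbours overlap, carrying such families $\om^i_t$.

Since the second statement is false, each overlap $I_i\cap I_{i+1}$ contains a general
$t_i$ for which there is a diffeomorphism $f_i$ with
$f_i^*\om^{i+1}_{t_i}=\om^i_{t_i}$. It fixes $\alpha_{t_i}$, so it acts trivially on
$H^2(Z;\R)$. Put $t_0=-1$ and $t_m=1$. The forms
$$
f_1^*\cdots f_{i-1}^*\,\om^i_t,\qquad t_{i-1}\leq t\leq t_i,
$$
fit together to a continuous path in the classes $\alpha_t$. This contradicts
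prop.\,\ref{nolift}.
\end{proof}

Blow-ups correspond to embedded balls, \cite{mp}. So the result can also be expressed on
the ball quotient itself.

\begin{cor}
For $X$ as above, at least one of the following statements is false.
\begin{enumerate}
\item Every class $\beta$ with $\beta^2>0$ and $\beta\cdot K>0$ contains a symplectic
form.
\item Cohomologous symplectic forms on $X$ are related by a diffeomorphism.
\item Every symplectic form $\om$ on $X$ compatible with the orientation admits an
embedded closed ball of any capacity $a$ with $a^2<[\om]^2$.
\item Any two symplectic embeddings of a closed ball into $(X,\om)$ differ by a
symplectomorphism.
\end{enumerate}
\end{cor}

\begin{proof}
Assume all four. Write $\alpha_t=\beta_t-aE$ with $\beta_t\in H^2(X;\R)$. Then $a>0$ is
constant, $\beta_t^2>a^2$ and $\beta_t\cdot K>0$. For general $t$, only the identity
automorphism of the lattice of $X$ fixes $\beta_t$. As in the last proof, the first two
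statements give a path of symplectic forms in the classes $\beta_t$, which we may take to
be smooth.

By the third statement, each of these forms admits a closed ball of capacity slightly
larger than $a$. By Moser's argument, the concentric ball of capacity $a$ persists in a
smooth family for nearby $t$. By the fourth statement, neighbouring local families can be
matched by symplectomorphisms at general values of $t$, and these act trivially on
$H^2(X;\R)$.

We thus obtain a continuous path of symplectic forms in the classes $\beta_t$, together
with a continuous path of embedded balls of capacity $a$. Blowing up the balls gives a
path of symplectic forms on $Z$ in the classes $\alpha_t$, which prop.\,\ref{nolift}
excludes.
\end{proof}

\end{document}
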